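\documentclass[12pt, oneside]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[scale=0.8]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}

\title[Amenability of full groups of subshifts]{Topological full groups of non-minimal subshifts: amenability, unavoidable sets, and dimension}
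\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the amenability of the topological full group of an arbitrary subshift. Let $\delta$ be the infimum of the Hausdorff dimensions of the sets which meet every minimal subset, where a word of length $n$ has size $1/n$. The group is amenable if $\delta<1$ and non-amenable if $\delta>2$. If the powers occurring in the subshift have bounded exponent, it is non-amenable as soon as $\delta>1$. These constants are optimal. For the union of the Sturmian subshifts with slopes in a compact set $K$ with bounded partial quotients, the transition takes place at $\dim_{\mathrm H}K=1/2$. It follows that the critical complexity exponent for non-amenability is $2$, which answers the amenability part of a question of Matte Bon.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the way in which the orbit structure of a symbolic dynamical system is reflected in a countable group attached to it, the topological full group. These groups were first used as invariants in the classification of Cantor systems \cite{GPS}. Later they supplied group theory with its first infinite finitely generated simple amenable groups \cite{Matui, JM}. We refer to \cite{Cor} for a survey.

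A \textit{subshift} is a closed subset $X\subseteq\cA^\Z$, where $\cA$ is a finite alphabet, such that $\sigma(X)=X$ for the left shift $\sigma$. Its \textit{complexity} $p_X(n)$ is the number of words of length $n$ occurring in $X$. The \textit{topological full group} $[[X]]$ consists of the homeomorphisms $x\mapsto\sigma^{k(x)}x$ with $k:X\to\Z$ continuous. The problem considered here is to decide for which $X$ this group is amenable.

If $X$ is minimal, then $[[X]]$ is amenable by the theorem of Juschenko and Monod \cite{JM}; see \cite{JNS} for extensions. Without minimality, Matte Bon \cite{MB} proved amenability when $p_X(n)=o(n^2/\log^2n)$ and there are no isolated periodic points. In the other direction, a construction of van Douwen \cite{vD} gives free subgroups in the full group of the full shift, and the same holds for every infinite irreducible shift of finite type \cite{BO}. These examples have positive entropy. Matte Bon noted that no example with zero entropy and non-amenable full group was known, and he asked how slowly the complexity of a subshift with non-amenable full group can grow \cite[Section 1.2]{MB}.

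Complexity alone cannot decide amenability, because minimal subshifts may have positive entropy. The relevant quantity turns out to be the size of the family of minimal subsets. Give a cylinder of length $n$ diameter about $1/n$, and let $\delta(X)$ be the infimum of the Hausdorff dimensions of the sets which meet every minimal subset of $X$. Let $\theta(X)\in[0,1]$ be the largest number such that all words of length $n$ in $X$ have least period at least $n^{\theta(X)-o(1)}$. Our main result (Corollary \ref{cor-am} and Theorem \ref{main}) is that, for every subshift $X$,
\begin{align*}
\delta(X)<1\quad&\Longrightarrow\quad [[X]]\ \textrm{is amenable},\\
\delta(X)>2-\theta(X)\quad&\Longrightarrow\quad [[X]]\ \textrm{is not amenable}.
\end{align*}
No assumption is made on the entropy or on the way $X$ is generated. If $X$ avoids $k$-th powers for some $k$, then $\theta(X)=1$, so $\delta(X)$ decides amenability except at the critical value $1$. In general, the bound $2-\theta$ is attained by an amenable example for each $\theta\in[0,1]$ (Theorem \ref{sharp}). A dimension also appears in the sufficient condition for the amenability of contracting self-similar groups given in \cite{MNZ}.

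As an application, let $X_K$ be the union of the Sturmian subshifts with slopes in a compact set $K$ of irrational numbers with uniformly bounded partial quotients. Then $[[X_K]]$ is amenable if $\dim_{\mathrm H}K<1/2$ and non-amenable if $\dim_{\mathrm H}K>1/2$ (Theorem \ref{sturm}). For instance, the partial quotients $\{1,3\}$ give an amenable group, and $\{1,2\}$ give a non-amenable one. We obtain non-amenable full groups with complexity $O(n^{2+\eps})$ for every $\eps>0$, so the exponent in Matte Bon's question is $2$ (Corollary \ref{exponent}).

The first implication above is a quantitative form of the argument of \cite{JM}, and most of the paper is occupied by the second. We do not construct free subgroups. Starting with an almost invariant vector, we repeatedly make it exactly invariant under finite subgroups defined by longer and longer words. Each time, this succeeds after a controlled number of words have been forbidden. In the end no sequence is left, and the forbidden words give the bound on $\delta(X)$.

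The sections are arranged in the following way. Section \ref{sec-prelim} introduces the two invariants, the groups and the markers. The sufficient condition for amenability is proved in Section \ref{sec-am}. Section \ref{sec-finite} describes the passage from almost invariance to exact invariance. It is used in Section \ref{sec-scale} to change scale, and the changes of scale are iterated in Section \ref{sec-main} to prove the necessary condition. Section \ref{sec-ex} contains the examples.

\section{Preliminaries and Notation}\label{sec-prelim}

Intervals of positions are intervals of integers, logarithms are in base $2$, and alphabets have at least two letters. We write $a\lesssim b$ if $a\leq cb$ for an absolute constant $c$.

\subsection{Unavoidable sets}
The length of a word $v$ is $|v|$, and its least period is $\per(v)\leq|v|$. Let $X$ be a subshift. The cylinder $[v]\subseteq X$ consists of the sequences in which $v$ occurs starting at position $-\lfloor|v|/2\rfloor$. The partition of $X$ according to $x_{[-n,n]}$ is denoted by $\cP_n$ or $\cP_n(X)$. Its atoms are nonempty, and unions of atoms are called \textit{$\cP_n$-measurable}.

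For a finite set $W$ of words, $X_W$ is the possibly empty subshift of the sequences in $X$ which contain no word of $W$. The set $W$ is \textit{unavoidable} if $X_W=\emptyset$. By compactness, the words of $W$ then occur with uniformly bounded gaps.

\begin{defn}
Let $X$ be a nonempty subshift. Define $\delta(X)\in[0,\infty]$ to be the infimum of the numbers $\alpha>0$ such that
$$\inf\Big\{\sum_{v\in W}|v|^{-\alpha}:\ W\ \textrm{is unavoidable}\Big\}=0.$$
Define $\theta(X)=\liminf \log\per(v)/\log|v|$, where $v$ runs through the words of $X$ and $|v|\to\infty$.
\end{defn}

Let the distance between $x\neq y$ be $1/(2k+1)$, where $k=\min\{|i|:x_i\neq y_i\}$.

\begin{lem}\label{hausdorff}
The number $\delta(X)$ is the infimum of $\dim_{\mathrm H}Z$ over the sets $Z\subseteq X$ which meet every minimal subset.
\end{lem}

\begin{proof}
If $Z$ is such a set and $\dim_{\mathrm H}Z<\alpha$, then $Z$ is covered by cylinders $[v]$ with $\sum|v|^{-\alpha}$ arbitrarily small. The translates of an open set meeting every minimal subset cover $X$, since their complement is closed and invariant and contains no minimal subset (cf.\ \cite[Lemma 3.1]{BNS}). By compactness, finitely many of these words form an unavoidable set.

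Conversely, let $\alpha>\delta(X)$. Choose unavoidable sets $W_k$ of words longer than $4k$ with $\sum_{v\in W_k}|v|^{-\alpha}<2^{-k}$. Let $O_k$ be the union of the sets $\sigma^j[v]$ with $v\in W_k$ and $|j|\leq k$. Each of these has diameter at most $2/|v|$, so $Z=\bigcap_l\bigcup_{k\geq l}O_k$ has dimension at most $\alpha$. A nonempty relatively open subset of a minimal set meets $O_k$ for all large $k$. By Baire's theorem, $Z$ meets every minimal set.
\end{proof}

\subsection{Full groups}
Let $Y$ be a subshift and let $Q$ be a finite set, whose elements are called \textit{sheets}. The integers act on $\Z\times Q$ by translating the first coordinate. Let $F(Y,Q)$ be the group of families $g=(g_y)_{y\in Y}$ of permutations of $\Z\times Q$ such that $y\mapsto g_y(z)$ is locally constant and
$$g_y(z+1)=g_{\sigma y}(z)+1,\qquad z\in\Z\times Q.$$
Denote by $|g|$ the largest distance by which some $g_y$ moves a first coordinate. For $Y=\emptyset$ the group is trivial.

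When there is one sheet we write $F(Y)$. Sending $g$ to the map $y\mapsto\sigma^{g_y(0)}y$ gives a homomorphism of $F(Y)$ onto $[[Y]]$. Its kernel embeds in $\mathrm C(Y,\Z)$ by $g\mapsto(y\mapsto g_y(0))$. Hence $F(Y)$ is amenable if and only if $[[Y]]$ is.

A \textit{shape} is a set $\Sigma\subseteq\Z\times Q$ with at most one point on each sheet, so its translates are pairwise disjoint. Its \textit{width} is the diameter of its projection to $\Z$. For a permutation $\pi$ of $\Sigma$ and a clopen set $V\subseteq Y$, define $\pi_V\in F(Y,Q)$ by
$$(\pi_V)_y(z+t)=\pi(z)+t\qquad\textrm{if $z\in\Sigma$ and $\sigma^ty\in V$},$$
all other points being fixed. These are the usual local permutations of \cite{Matui, Nek}. The element $\pi_V$ is unchanged if $\pi$ is translated by $t$ and $V$ is replaced by $\sigma^{-t}V$. For a fixed shape, the map $\pi\mapsto\pi_V$ is a homomorphism. If $V\cap V'=\emptyset$, then $\pi_V$ commutes with $\pi'_{V'}$, and $\pi_{V\cup V'}=\pi_V\pi_{V'}$.

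The group $F(Y,Q)$ acts on $\ell^2(F(Y,Q))$ by left translation. If $\gamma$ is a $3$-cycle of a shape and $V$ is the disjoint union of clopen sets $V_k$, then
\begin{equation}\label{subadd}
\norm{\psi-\gamma_V\psi}^2\leq\sum_k\norm{\psi-\gamma_{V_k}\psi}^2.
\end{equation}
Indeed, the unitaries $\gamma_{V_k}$ can be diagonalized simultaneously, and $|1-\zeta|^2\in\{0,3\}$ when $\zeta^3=1$.

A \textit{state over $Y$} is a finitely supported unit vector $\psi\in\ell^2(F(Y,Q))$. Put
$$\diam\psi=\max\{|gh^{-1}|:\ g,h\in\supp\psi\}.$$
Then $\langle g\psi,\psi\rangle=0$ whenever $|g|>\diam\psi$.

\begin{lem}\label{restrict}
Let $\psi$ be a state over $Y$.
\begin{enumerate}
\item If $Y'\subseteq Y$ is a subshift, there is a state $\psi'$ over $Y'$ such that $\diam\psi'\leq\diam\psi$ and $\norm{\psi'-(g|_{Y'})\psi'}\leq\norm{\psi-g\psi}$ for all $g$.
\item If $\iota:F(Y',Q)\to F(Y,Q)$ is an injective homomorphism with $|\iota(h)|\geq s|h|$, there is a state $\psi'$ over $Y'$ such that $\diam\psi'\leq2s^{-1}\diam\psi$ and $\norm{\psi'-h\psi'}\leq\norm{\psi-\iota(h)\psi}$ for all $h$.
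\end{enumerate}
\end{lem}

\begin{proof}
In (1), let $\psi'(h)$ be the $\ell^2$-norm of $\psi$ on $\{g: g|_{Y'}=h\}$. In (2), choose one element $g_k\in\supp\psi$ in each right coset of the image of $\iota$ which meets $\supp\psi$, and put $\psi'(h)=(\sum_k|\psi(\iota(h)g_k)|^2)^{1/2}$. Then $s|h|\leq\diam\psi$ on $\supp\psi'$. In both cases the norm estimate follows from the triangle inequality.
\end{proof}

\subsection{Markers}
An \textit{$s$-marker} is a clopen set $U\subseteq Y$ which every orbit visits infinitely often in both directions, with consecutive visits at distance between $s$ and $2s$. For $y\in U$, let $t_k(y)$, $k\in\Z$, be the successive visiting times, with $t_0(y)=0$. The sequence of words $y_{[t_k,t_{k+1})}$ identifies $U$, equipped with the return map, with a subshift $Y^U$. If $Y\subseteq\cA^\Z$, the alphabet of $Y^U$ has at most $|\cA|^{3s}$ letters.

For $0\leq j<s$, the injections $(k,i)\mapsto(t_k(y)+j,i)$ define an embedding
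$$\iota_j:F(Y^U,Q)\to F(Y,Q),\qquad |\iota_j(h)|\geq s|h|.$$
Similarly, if $Q=[0,s-1]$, the injections $(k,i)\mapsto t_k(y)+i$ embed $F(Y^U,Q)$ in $F(Y)$.

We need a quantitative version of Krieger's marker lemma \cite{Krieger}. The proof is the colour reduction method of distributed computing; see \cite{Linial}.

\begin{lem}\label{marker}
Suppose that every word of length $r$ in $Y\subseteq\cA^\Z$ has least period at least $s$. Then $Y$ has a $\cP_{r+R}$-measurable $s$-marker, where $R\lesssim s^5\log^4(4rs\log|\cA|)$.
\end{lem}

\begin{proof}
Call $\sigma^iy$, $0<|i|<s$, the neighbours of $y$. The colouring $y\mapsto y_{[0,r)}$ gives different colours to neighbours. Let $f:Y\to[0,J)$ be any colouring with this property. The product of the differences $f(y)-f(\sigma^iy)$ over the neighbours has at most $2s\log J$ prime divisors. So the least prime $q(y)$ which does not divide it is at most $(4s\log J)^2$. The colouring $y\mapsto(q(y),f(y)\bmod q(y))$ still separates neighbours. It has at most $(4s\log J)^4$ colours, and the radius on which it depends has grown by at most $s$.

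After two such steps there are at most $(16s\log(4rs\log|\cA|))^4$ colours. Go through these colours in turn, adding to $U$ the points of the current colour which have no neighbour in $U$. Each round adds at most $s$ to the radius, and the resulting set is an $s$-marker.
\end{proof}

\section{Subshifts with small unavoidable sets}\label{sec-am}

The argument of this section follows \cite{JM, JNS}: one cuts the orbits and spreads each cut over a long interval. Here the cuts are made in all words of an unavoidable set at once.

Let $\mathcal C$ be the set of subsets of $\Z$ having finite symmetric difference with $\N$. Say that $g\in F(X)$ is \textit{$r$-local} if $|g|\leq r$ and $g_x(0)$ depends only on $x_{[-r,r]}$.

\begin{lem}\label{cut}
Let $v$ be a word of $X$ with $|v|\geq1000r$, where $r\geq1$. There is a finitely supported unit vector $\xi_v\geq0$ in $\ell^2(\mathcal C)$ with the following property. If $g$ is $r$-local and $\eta\in\supp\xi_v$, then $g_x\eta$ does not depend on $x\in[v]$, and
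$$1-\langle g_x\xi_v,\xi_v\rangle\lesssim r^2\per(v)/|v|^2.$$
\end{lem}

\begin{proof}
Put $h=\lfloor|v|/4\rfloor$, $p=\per(v)$ and $J=[-h-2r,h+2r]$. The sets in the support of $\xi_v$ will satisfy $[h,\infty)\subseteq\eta\subseteq(-h,\infty)$. For such sets,
$$g_x\eta=g_x(\eta\cap J)\cup[h+r,\infty),$$
and the restriction of $g_x$ to $J$ is determined by $v$.

Suppose that $p>h/10$. Let $\varphi_t$ be $0$ for $t\leq-h$, be $\pi/2$ for $t\geq h$, and be linear in between. Let $\xi_v^2$ be the law of the random set which contains each $t$ independently with probability $\sin^2\varphi_t$. Then
$$\langle g_x\xi_v,\xi_v\rangle=\prod_t\cos(\varphi_t-\varphi_{g_x(t)})\geq1-2r^2/h\geq1-20r^2p/h^2.$$

Suppose that $p\leq h/10$. The function $g_x(t)-t$ has period $p$ on $J$, so $g_x|_J$ extends to a map $\bar g$ of $\Z$ commuting with translation by $p$. If $t,t'\in[0,p)$ and $\bar g(t')=\bar g(t)+kp$, then $t+kp\in J$, and hence $t'=t+kp$. Therefore $\bar g$ permutes the residue classes modulo $p$, translating each by at most $r$. By the formula above, $g_x\eta=\bar g\eta$.

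Let $f(t)=\max(0,1-|t|/h)$. In each residue class $a$ choose, independently, a point $\tau_a$ with probability proportional to $f(\tau_a)^2$. Let $\xi_v^2$ be the law of the set $\bigcup_a\{t\in a:t\geq\tau_a\}$. Then $\langle g_x\xi_v,\xi_v\rangle$ is the product over $a$ of the cosines of the angles between $f$ and $f\circ\bar g$ in $\ell^2(a)$. In this space,
$$\norm{f}^2\geq\frac{h}{5p}\qquad\textrm{and}\qquad\norm{f-f\circ\bar g}^2\leq\frac{3h}{p}\cdot\frac{r^2}{h^2}.$$
So each of the $p$ cosines is at least $1-30r^2/h^2$.
\end{proof}

\begin{thm}\label{amenable}
Suppose that for every $\eps>0$ the subshift $X$ has an unavoidable set $W$ with
$$\sum_{v\in W}\frac{\per(v)}{|v|^2}<\eps.$$
Then $[[X]]$ is amenable.
\end{thm}

\begin{proof}
Fix $r$, and take $W$ for a small $\eps$, so that all its words have length at least $1000r$. We may assume that they occur in $X$. Let $\Omega$ be the set of tuples $(\eta_v)_{v\in W}$ of locally constant maps $\eta_v:[v]\to\mathcal C$. The group $F(X)$ acts on $\Omega$ by $(g\eta)_v(x)=g_x\eta_v(x)$.

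The stabilizers are locally finite, as in Putnam's orbit-cutting argument \cite{Putnam}. Indeed, given $\eta\in\Omega$, choose $R$ such that $[R,\infty)\subseteq\eta_v(x)\subseteq[-R,\infty)$ for all $v$ and $x$. For $x\in X$ and $t\in\Z$, there are $a<t-R$ and $b>t+R$, at uniformly bounded distance from $t$, such that $\sigma^ax\in[v]$ and $\sigma^bx\in[w]$ for some $v,w\in W$. The set
$$(a+\eta_v(\sigma^ax))\setminus(b+\eta_w(\sigma^bx))$$
contains $t$, has bounded size, and is preserved by $g_x$ whenever $g$ fixes $\eta$. So the stabilizer embeds in a power of a finite symmetric group. It follows that $\ell^2(\Omega)$ is weakly contained in the regular representation.

Regard $\xi=\bigotimes_v\xi_v$ as a vector supported on the tuples of constant maps. By Lemma \ref{cut}, $1-\langle g\xi,\xi\rangle\lesssim r^2\eps$ for all $r$-local $g$. Since $r$ and $\eps$ are arbitrary, the regular representation of $F(X)$ weakly contains the trivial one.
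\end{proof}

\begin{cor}\label{cor-am}
The group $[[X]]$ is amenable if $\delta(X)<1$, and in particular if $X$ has at most countably many minimal subsets. It is also amenable if $\liminf p_X(n)/n^2=0$.
\end{cor}

\begin{proof}
The first statement follows from $\per(v)\leq|v|$ and Lemma \ref{hausdorff}. For the second, choose a maximal family of words $u$ of $X$ of length $3n$ whose sets of subwords of length $2n$ are pairwise disjoint. Each such subword of $u$ contains the middle third $v$ of $u$. By maximality, the middle thirds form an unavoidable set. The first $\per(v)$ subwords of $u$ of length $2n$ are distinct, so $\sum\per(v)/|v|^2\leq p_X(2n)/n^2$.
\end{proof}

\section{Finite subgroups and almost invariant vectors}\label{sec-finite}

\begin{lem}\label{alt}
Consider a unitary representation of $\Alt(\Sigma)$, where $|\Sigma|=N\geq8$. Let $P$ be the projection onto the invariant vectors. For $I\subseteq\Sigma$, let $P^I$ be the projection onto the vectors invariant under $\Alt(\Sigma\setminus I)$. Then
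\begin{enumerate}
\item $\norm{\phi-P\phi}^2\leq N\,\mathbb E_\tau\norm{\phi-\tau\phi}^2$, where $\tau$ is a uniformly random $3$-cycle;
\item $\sum_{|I|=3}(P^I-P)\leq5N^2(1-P)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This is a standard spectral gap estimate (cf.\ \cite{DS}). Let $\lambda_N$ be the best constant in $\mathbb E_\tau|1-\tau|^2\geq\lambda_N(1-P)$, so that $\lambda_3=3$. For $N\geq4$, the only nontrivial irreducible representation with a nonzero vector fixed by a point stabilizer is the standard one. On it, the central element $N^{-1}\sum_zP^{\{z\}}$ is the scalar $1/(N-1)$. Averaging over the point stabilizers gives $\lambda_N\geq\frac{N-2}{N-1}\lambda_{N-1}$, and hence $\lambda_N\geq6/(N-1)$.

(2) Put $R_I=P^I-P$. These are projections below $1-P$. For disjoint triples $I,J$, the operator $P^IP^J$ is the average over the set
$$\Alt(\Sigma\setminus I)\Alt(\Sigma\setminus J)=\{g\in\Alt(\Sigma):\ gJ\cap I=\emptyset\},$$
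whose complement has proportion at most $9/N$. Thus $\norm{R_IR_J}=\norm{P^IP^J-P}\leq18/N$. The norm of $\sum R_I$ is the norm of the operator matrix $(R_IR_J)$. By the Schur test, it is at most $3\binom N2+\frac{18}{N}\binom N3\leq5N^2$.
\end{proof}

For the rest of this section, let $|Q|=N\geq8$, and fix the following data:
\begin{itemize}
\item a shape $\Sigma$ with $N$ points, and an integer $R$;
\item a shape $\Theta$ and an integer $r\geq0$, such that $|t-t'|+r\leq R$ whenever $(t,i)\in\Sigma$ and $(t',i)\in\Theta$;
\item a nonempty set $O\subseteq\Z$ and an integer $n\geq0$, such that $|t|+n\leq R$ for $t\in O$.
\end{itemize}
For $B\in\cP_R$, let $P_B$ be the projection onto the vectors fixed by all $\pi_B$, $\pi\in\Alt(\Sigma)$. These elements generate a finite group $\Gamma=\prod_{B\in\cP_R}\Alt(\Sigma)$, and the $P_B$ are central in its group algebra.

Let $\Lambda(B)=\{y_{[t-n,t+n]}:t\in O\}$, where $y\in B$. A family $\cS\subseteq\cP_R$ is \textit{independent} if the sets $\Lambda(B)$, $B\in\cS$, are pairwise disjoint. Finally, put
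$$\cD(\phi)=N^{-2}\sum_{\gamma}\sum_{C\in\cP_r}\norm{\phi-\gamma_C\phi}^2,$$
where $\gamma$ runs through the $3$-cycles of $\Theta$. The same formula defines $\cD$ over any subshift of $Y$.

The next proposition is related to the detectability lemma for local Hamiltonians \cite{AALV, AAV}. Its essential feature is that the estimate does not depend on the number of atoms.

\begin{prop}\label{measure}
Let $H$ be a bounded positive operator which commutes with all $P_B$ and satisfies
\begin{equation}\label{dominate}
\sum_{B\in\cS}(1-P_B)\leq H\qquad\textrm{for every independent family $\cS$}.
\end{equation}
Let $\psi$ be a state over $Y$. Then there are a set $W$ of words of length $2n+1$ and a state $\psi'$ over $Y_W$ such that
\begin{enumerate}
\item $\pi_B\psi'=\psi'$ for all $\pi\in\Alt(\Sigma)$ and $B\in\cP_R(Y_W)$;
\item $|W|/|O|+\cD(\psi')\lesssim\cD(\psi)+\langle H\psi,\psi\rangle$;
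\item $\diam\psi'\leq\diam\psi+2\,\mathrm{width}(\Sigma)$.
\end{enumerate}
\end{prop}

\begin{proof}
Order $\cP_R$ linearly. For $\cE\subseteq\cP_R$, let $G(\cE)$ be the maximal independent subfamily obtained by going through $\cE$ in order and keeping an atom whenever possible. This rule is stable, in the sense used for sample compression in \cite{BHMZ}:
\begin{equation}\label{stable}
G(\cE)\subseteq\cE'\subseteq\cE\quad\Longrightarrow\quad G(\cE')=G(\cE).
\end{equation}
For an independent family $\cS$, put
\begin{equation}\label{Pi}
\Pi_\cS=\sum_{G(\cE)=\cS}\ \prod_{B\in\cE}(1-P_B)\prod_{B\notin\cE}P_B.
\end{equation}
These are orthogonal projections with sum $1$, and they commute with $H$. On the range of $\Pi_\cS$, the left side of \eqref{dominate} equals $|\cS|$. Hence
\begin{equation}\label{count}
\sum_\cS|\cS|\,\norm{\Pi_\cS\psi}^2\leq\langle H\psi,\psi\rangle.
\end{equation}

Next we estimate the effect of these projections on $\cD$. Let $b=(\gamma,C)$ index a term of $\cD$. Say that $b$ \textit{meets} $B$ if $\sigma^tB\cap\sigma^{t'}C\neq\emptyset$ for some points $(t,i)\in\Sigma$ and $(t',i)\in\supp\gamma$ on a common sheet. In this case, let $I\subseteq\Sigma$ be the three points on the sheets of $\gamma$, and let $P_B^b$ be the projection onto the vectors fixed by all $\pi_B$, $\pi\in\Alt(\Sigma\setminus I)$. Otherwise, put $P_B^b=P_B$. In either case $P_B^b$ commutes with $\gamma_C$, because it is an average of elements whose supports are disjoint from that of $\gamma_C$.

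Each set $\sigma^{t-t'}B$ above lies in a single atom of $\cP_r$. So, for given $B$ and $I$, at most two cycles $\gamma$ occur, each with at most three atoms $C$. By Lemma \ref{alt}(2),
\begin{equation}\label{influence}
N^{-2}\sum_b(P_B^b-P_B)\leq30(1-P_B).
\end{equation}

Define $\Pi_\cS^b$ by \eqref{Pi} with $P_B^b$ in place of $P_B$, and put $\chi_B=\sum_{\cS\ni B}\Pi_\cS$. We claim that
\begin{equation}\label{pivot}
\sum_\cS(\Pi_\cS-\Pi_\cS^b)^2\leq2\sum_B\chi_B(P_B^b-P_B).
\end{equation}
For a fixed $b$, all the projections here commute. On a joint eigenspace, let $\cE=\{B:P_B=0\}$ and $\cE'=\{B:P_B^b=0\}\subseteq\cE$. The left side is $0$ if $G(\cE)=G(\cE')$, and is $2$ otherwise. In the second case, \eqref{stable} gives some $B\in G(\cE)\setminus\cE'$, and this atom contributes $2$ to the right side. This proves the claim.

Since $\Pi_\cS^b$ commutes with $\gamma_C$, one has
$$\norm{(1-\gamma_C)\Pi_\cS\psi}^2\leq2\norm{\Pi_\cS^b(1-\gamma_C)\psi}^2+8\norm{(\Pi_\cS-\Pi_\cS^b)\psi}^2.$$
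Sum over $\cS$ and $b$. By \eqref{pivot}, \eqref{influence} and the centrality of $\chi_B$, we get
$$\sum_\cS\cD(\Pi_\cS\psi)\leq2\cD(\psi)+480\sum_B\langle\chi_B\psi,\psi\rangle=2\cD(\psi)+480\sum_\cS|\cS|\,\norm{\Pi_\cS\psi}^2.$$
The numbers $\norm{\Pi_\cS\psi}^2$ add up to $1$. In view of \eqref{count}, there is therefore a family $\cS$ with $\Pi_\cS\psi\neq0$ such that $\phi=\Pi_\cS\psi/\norm{\Pi_\cS\psi}$ satisfies
$$|\cS|+\cD(\phi)\leq2\cD(\psi)+481\langle H\psi,\psi\rangle.$$

Let $W=\bigcup_{B\in\cS}\Lambda(B)$. If an atom $B$ meets $Y_W$, then $\Lambda(B)\cap W=\emptyset$. By maximality, $B$ belongs to no $\cE$ with $G(\cE)=\cS$, and so $P_B\phi=\phi$. The operator $\Pi_\cS$ is a linear combination of elements $g\in\Gamma$, and these satisfy $|g|\leq\mathrm{width}(\Sigma)$. Hence $\diam\phi\leq\diam\psi+2\,\mathrm{width}(\Sigma)$. It remains to apply Lemma \ref{restrict}(1) to $\phi$.
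\end{proof}

\section{From short words to long words}\label{sec-scale}

Fix integers $m\geq1$ and $L\geq100$, and put
$$M=30mL,\qquad N=2M+3,\qquad Q=[0,N-1].$$

\begin{defn}
For $d\geq0$, a \textit{$d$-link} is a $3$-cycle of a shape $\{(0,i),(0,j),(d,k)\}$, where $i,j,k$ are distinct sheets. For a state $\psi$ and a finite set $D$ of positive integers, the \textit{energy} of $\psi$ is
$$E_{n,D}(\psi)=\max_\gamma\sum_{C\in\cP_n}\norm{\psi-\gamma_C\psi}^2,$$
where $\gamma$ runs through the $d$-links with $d\in D\cup\{0\}$.
\end{defn}

We shall multiply the scale $n$ by $L$ at the cost of a factor of order $L^2$ in the energy. Then we shall recover a factor close to $s$ by passing to an $s$-marker. These two operations account for the two terms of the exponent $2-\theta$.

\subsection{Enlarging the scale}
Let $D\subseteq[1,n]$ satisfy $n\in D$ and $|D|\leq m$. Define a walk $t_0,\dots,t_{M+1}$ in $\Z$ as follows. It goes from $-2Ln$ to $2Ln$ by steps of length $n$, making on the way one excursion $0\to d\to0$ for each $d\in D$. It pauses (makes a step of length zero) $L$ times at each point of $D\cup\{Ln\}$, and once at $2Ln$. This uses at most $7mL$ steps. All remaining steps are pauses at $0$.

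Put $b_i=\min(t_i,t_{i+1})$ for $0\leq i\leq M$, and define the shape $\Sigma=\{z_0,\dots,z_{N-1}\}$ by
$$z_{2i}=(t_i,2i),\qquad z_{2i+1}=(b_i,2i+1).$$
It has width $4Ln$. At least $N/2$ of its points lie over $0$, and at least $L$ lie over each point of $D\cup\{Ln\}$. The cycle $\gamma_i=(z_{2i}\ z_{2i+1}\ z_{2i+2})$ is the translate by $b_i$ of a $d$-link with $d\in D\cup\{0\}$.

Let $R=(2L+1)n$ and $B\in\cP_R$. Let $C_i\in\cP_n$ be the atom containing $\sigma^{b_i}B$, and put
$$V_i=\sigma^{-b_i}C_i,\qquad g_i=(\gamma_i)_{V_i}.$$
Each $V_i$ is $\cP_R$-measurable. The $b_i$ include all multiples of $n$ in $[-2Ln,2Ln]$, so $\bigcap_iV_i=B$. The next lemma is an economical form of the commutator calculation behind Matui's finite generation theorem \cite{Matui}.

\begin{lem}\label{word}
For every $3$-cycle $\tau$ of $\Sigma$, the element $\tau_B$ is a product of elements $g_i^{\pm1}$ in which each index $i$ occurs at most $16$ times.
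\end{lem}

\begin{proof}
We calculate in $\prod_{B'\in\cP_R}\Alt(\Sigma)$. The coordinate of $g_i$ at $B'$ is $\gamma_i$ if $B'\subseteq V_i$, and is trivial otherwise. Put $f=g_1g_2\cdots g_{M-1}$. Each coordinate of $f$ fixes $z_{2M+1}$ and $z_{2M+2}$ and sends $z_{2M}$ to some $z_{2j}$ with $j\geq1$. Here $j=1$ exactly when $B'\subseteq V_1\cap\dots\cap V_{M-1}$. Thus the coordinates of $g_0$ and $fg_Mf^{-1}$ at $B'\neq B$ have disjoint supports. At $B$, they are $3$-cycles with exactly one common point. Therefore
$$[g_0,fg_Mf^{-1}]=\kappa_B$$
for a $3$-cycle $\kappa$. Each index occurs at most four times in this commutator.

Any three-point subset of $\Sigma$ can be moved onto $\{z_0,z_1,z_2\}$ in at most three rounds. In each round, first make $z_2$ unoccupied, using $\gamma_0^{\pm1}$ if necessary. Then bring a point of the subset from outside $\{z_0,z_1,z_2\}$ to $z_2$ by a product $\gamma_1\cdots\gamma_{i-1}\gamma_i^{\pm1}$, which fixes $z_0$ and $z_1$. Applying this to both supports, we find a word $g$, using each index at most six times, whose coordinate at $B$ maps $\supp\kappa$ onto $\supp\tau$. Then $\tau_B=g\kappa_B^{\pm1}g^{-1}$.
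\end{proof}

\begin{prop}\label{enlarge}
There is an absolute constant $c_1$ with the following property. Let $D$ be as above, let $\psi$ be a state over $Y$, and put $e=E_{n,D}(\psi)$.
\begin{enumerate}
\item There are a set $W$ of at most $c_1N^4e$ words of length $2n+1$ and a state $\psi'$ over $Y_W$ such that
$$E_{Ln,\,D\cup\{Ln\}}(\psi')\leq c_1m^3L^2e\qquad\textrm{and}\qquad\diam\psi'\leq\diam\psi+8Ln.$$
\item If $\diam\psi<2Ln$, then $Y$ has an unavoidable set of at most $c_1N^4e$ words of length $2n+1$.
\end{enumerate}
\end{prop}

\begin{proof}
Use the notation of Section \ref{sec-finite} for the shape $\Sigma$ and the set $O=\{b_0,\dots,b_M\}$. Lemma \ref{alt}(1), Lemma \ref{word} and the Cauchy--Schwarz inequality give
$$\norm{\phi-P_B\phi}^2\leq256N^2\sum_{i=0}^M\norm{\phi-g_i\phi}^2$$
for every vector $\phi$. Different members of an independent family involve different atoms $C_i$. So \eqref{dominate} holds for
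$$H_1=256N^2\sum_{i=0}^M\sum_{C\in\cP_n}\big|1-(\gamma_i)_{\sigma^{-b_i}C}\big|^2.$$
This operator lies in the group algebra of $\Gamma$, and hence commutes with all $P_B$. Moreover, $\langle H_1\psi,\psi\rangle\leq256N^3e$.

Let us first prove (2). At least half of the permutations $\pi\in\Alt(\Sigma)$ send $z_0$ to a point over $0$. For these, $|\pi_B|\geq2Ln$, and so $\langle\pi_B\psi,\psi\rangle=0$. Thus $\langle P_B\psi,\psi\rangle\leq1/2$ for every $B$. By \eqref{dominate}, a maximal independent family $\cS\subseteq\cP_R$ has at most $512N^3e$ members. By maximality, $\bigcup_{B\in\cS}\Lambda(B)$ is unavoidable.

To prove (1), we apply Proposition \ref{measure} twice. Put $\Sigma_0=\{0\}\times Q$.

\textit{First application.} Take the shape $\Sigma$ and the set $O$ as above, with $\Theta=\Sigma_0$ and $r=n$. The corresponding form $\cD_1$ satisfies $\cD_1(\psi)\leq Ne$. We obtain a set $W_1$ and a state $\psi_1$ over $Y_1=Y_{W_1}$ such that
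$$|W_1|\lesssim N^4e,\qquad\cD_1(\psi_1)\lesssim N^3e,\qquad\diam\psi_1\leq\diam\psi+8Ln,$$
and
\begin{equation}\label{hard}
\pi_B\psi_1=\psi_1,\qquad\pi\in\Alt(\Sigma),\ B\in\cP_R(Y_1).
\end{equation}

\textit{Second application.} Work over $Y_1$, with $\Sigma_0$ in place of $\Sigma$, with the same $R$ and $n$, and with
$$O=\{0\},\qquad\Theta=\Sigma\cap([0,Ln]\times Q),\qquad r=Ln.$$
These data are admissible because $2Ln\leq R$. Denote the projections by $P_B^0$ and the form by $\cD_2$. By \eqref{hard}, $\cD_2(\psi_1)=0$. A family is now independent when its members lie in different atoms of $\cP_n$.

We need an operator satisfying \eqref{dominate}. Let $B\in\cP_R$ lie in $C\in\cP_n$. Choose distinct points $x_1,x_2,x_3\in\Sigma_0$ uniformly at random. Then choose distinct points $u_1,u_2,u_3,w_1,w_2,w_3$ uniformly in $(\Sigma\cap\Sigma_0)\setminus\{x_1,x_2,x_3\}$. Put
$$\tau=(x_1\ x_2\ x_3),\qquad\eta=(u_1\ u_2\ u_3),\qquad\rho_k=(u_k\ x_k\ w_k),\qquad\rho=\rho_1\rho_2\rho_3.$$
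Then $\tau_B=\rho_C\eta_B\rho_C^{-1}$, so
$$\norm{\phi-\tau_B\phi}\leq\norm{\phi-\eta_B\phi}+2\sum_{k=1}^3\norm{\phi-(\rho_k)_C\phi}.$$
Since $|\Sigma\cap\Sigma_0|\geq N/2$, each $\rho_k$ takes any given value with probability $\lesssim N^{-3}$. By Lemma \ref{alt}(1), condition \eqref{dominate} therefore holds for an absolute constant multiple $H_2$ of
$$N^{-2}\sum_\gamma\sum_{C\in\cP_n}|1-\gamma_C|^2+N\sum_\eta\sum_{B\in\cP_R}|1-\eta_B|^2.$$
Here $\gamma$ and $\eta$ run through the $3$-cycles of $\Sigma_0$ and of $\Sigma\cap\Sigma_0$, respectively. This operator lies in the group algebra of $\prod_B\Alt(\Sigma_0)$, so it commutes with all $P_B^0$. Its second sum annihilates $\psi_1$ by \eqref{hard}. Hence $\langle H_2\psi_1,\psi_1\rangle\lesssim\cD_1(\psi_1)\lesssim N^3e$.

We obtain a set $W_2$ and a state $\psi'$ over $Y_W$, where $W=W_1\cup W_2$, such that
$$|W_2|+\cD_2(\psi')\lesssim N^3e\qquad\textrm{and}\qquad\diam\psi'\leq\diam\psi_1.$$
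The state $\psi'$ is fixed by $\pi_V$ for all $\pi\in\Alt(\Sigma_0)$ and all $\cP_R$-measurable $V$. In particular, the $0$-links contribute nothing to its energy.

Taking $V=Y_W$, we see that $\psi'$ is invariant under all even permutations of the sheets. These act transitively on the $d$-links. So, for fixed $d\in D\cup\{Ln\}$, the sum $\sum_{C\in\cP_{Ln}}\norm{\psi'-\gamma_C\psi'}^2$ is the same for all $d$-links $\gamma$. At least $(N/2)(N/2-1)L\geq N^2L/5$ of these links are cycles of $\Theta$. Hence this sum is at most
$$5\cD_2(\psi')/L\lesssim N^3e/L\lesssim m^3L^2e,$$
which completes the proof.
\end{proof}

\subsection{Passing to a marker}
An $s$-marker gives $s$ disjoint copies of the induced subshift, and we keep one with small energy. The return times are irregular, so the new links have to be assembled from old links of several lengths. This is the reason for carrying along the set $D$.

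\begin{prop}\label{induce}
There is a constant $c_2=c_2(m,L)$ with the following property. Let $s,n'\geq1$ and $\ell\geq2$ be integers, and suppose that $n=Lsn'\leq\ell^m$. Let $D$ contain all powers $\ell^h<n$, $h\geq0$, and let $D'\subseteq[1,n']$ have at most $m$ elements. Let $U$ be a $\cP_{\lfloor n/2\rfloor}$-measurable $s$-marker of $Y$. Then for every state $\psi$ over $Y$ there is a state $\psi'$ over $Y^U$ with
$$E_{n',D'}(\psi')\leq c_2\ell^3s^{-1}E_{n,D}(\psi)\qquad\textrm{and}\qquad\diam\psi'\leq2s^{-1}\diam\psi.$$
\end{prop}

\begin{proof}
Put $e=E_{n,D}(\psi)$, and let $\beta(V,d)$ be the maximum of $\norm{\psi-\gamma_V\psi}$ over the $d$-links $\gamma$. Then $\sum_{C\in\cP_n}\beta(C,d)^2\leq N^3e$ for $d\in D\cup\{0\}$. Moreover,
\begin{equation}\label{triangle}
\beta(V,a+d)\leq\beta(V,a)+2\beta(\sigma^aV,d).
\end{equation}
Indeed, for distinct sheets $i_1,\dots,i_5$, conjugation by $((a,i_4)\ (a,i_3)\ (a+d,i_5))$ turns $((0,i_1)\ (0,i_2)\ (a,i_3))$ into $((0,i_1)\ (0,i_2)\ (a+d,i_5))$, and the five points form a shape.

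Fix $d\in D'\cup\{0\}$ and a $d$-link $\gamma$. Regard $C'\in\cP_{n'}(Y^U)$ as a subset of $U$. On it, $t_d$ has a constant value $\Delta\leq2sn'<n$. For $0\leq j<s$, we have $\iota_j(\gamma_{C'})=\tilde\gamma_{\sigma^jC'}$, where $\tilde\gamma$ is a $\Delta$-link.

Write $\Delta$ in base $\ell$, and go from $0$ to $\Delta$ by the corresponding steps, the longest ones first. There are fewer than $m\ell$ steps. Denote a step from $a$ to $a+\ell^h$ by $(a,h)$. It satisfies
\begin{equation}\label{digits}
a\in\ell^h\Z,\qquad0<\Delta-a<\ell^{h+1}.
\end{equation}
By \eqref{triangle} and the Cauchy--Schwarz inequality,
\begin{equation}\label{path}
\norm{\psi-\iota_j(\gamma_{C'})\psi}^2\leq4m\ell\Big(\beta(\sigma^jC',0)^2+\sum_{(a,h)}\beta(\sigma^{j+a}C',\ell^h)^2\Big).
\end{equation}
Membership in $C'$ is determined by the coordinates within distance $n/2+4sn'$ of $0$, and $j+a\leq3sn'$. Since $7sn'\leq n/2$, all sets on the right of \eqref{path} are $\cP_n$-measurable. By \eqref{subadd}, we may split them into atoms.

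The sets $\sigma^jC'$ are pairwise disjoint. For the other terms, fix $h$ and $C\in\cP_n$. We claim that $C\subseteq\sigma^{j+a}C'$ for at most $4\ell^2$ triples $(j,C',a)$ such that $(a,h)$ is a step belonging to $C'$. Pick $y\in C$. Such a triple gives a time $u=-j-a$ with $\sigma^uy\in C'$. This time determines $C'$, and then there are fewer than $\ell$ choices for $a$, each of which determines $j$. So it suffices to show that at most $4\ell$ times $u$ occur.

By \eqref{digits}, $u$ lies in $(-s,0]+\ell^h\Z$, and $u+\Delta$ lies in $(-s,\ell^{h+1})$. The latter interval contains at most $\ell^{h+1}/s+2$ visits of the orbit of $y$ to $U$. Since $u+\Delta$ is the $d$-th visit after $u$, the possible times $u$ are among that many consecutive visits. If $\ell^h\leq s$, there are at most $\ell+2$ of them. If $\ell^h>s$, they lie in an interval of length at most $(2\ell+2)\ell^h$. This interval meets at most $2\ell+4$ of the intervals $(-s,0]+k\ell^h$, and each of these contains at most one visit. The claim follows.

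Summing \eqref{path}, we obtain
$$\sum_{j=0}^{s-1}\sum_{C'}\norm{\psi-\iota_j(\gamma_{C'})\psi}^2\leq4m\ell(1+4m\ell^2)N^3e.$$
Now sum over the at most $(m+1)N^3$ links $\gamma$, choose the $j$ with the smallest contribution, and apply Lemma \ref{restrict}(2) to $\iota_j$.
\end{proof}

\section{Subshifts with amenable full group}\label{sec-main}

\begin{thm}\label{main}
Let $X\subseteq\cA^\Z$ be a subshift such that $[[X]]$ is amenable. Then every nonempty subshift $Z\subseteq X$ satisfies
$$\delta(Z)\leq2-\theta(Z).$$
\end{thm}

\begin{proof}
Let $\alpha>2-\theta(Z)$. We shall construct unavoidable sets for $Z$ with $\sum|v|^{-\alpha}$ arbitrarily small.

\textit{The parameters.} Choose $\theta\in[0,1)$ and $\eps>0$ such that either $\theta=0$ or $\theta<\theta(Z)$, and such that
$$6\eps<1-\theta,\qquad2-\theta+9\eps<\alpha.$$
Put $m=\lceil2\eps^{-2}\rceil+2$, and choose $L\geq100$ with $c_1m^3\leq L^\eps$. This fixes $N$ and $Q$. Let $k_0$ be a large integer, depending only on these data and on $Z$. For $j\geq0$, define
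\begin{gather*}
q_j=\lceil\eps k_j\rceil,\qquad k_{j+1}=k_j+q_j,\qquad s_j=L^{\lfloor\theta q_j\rfloor},\qquad\ell_j=L^{\lceil\eps q_j\rceil},\\
S_j=s_0\cdots s_{j-1},\qquad n_j=L^{k_j}/S_j,\qquad\bar n_j=L^{q_j+1}n_j.
\end{gather*}
Then $k_j\geq(1+\eps)^jk_0$, and
$$S_j\leq L^{\theta k_j},\qquad n_j\geq L^{6\eps k_j},\qquad\bar n_j=Ls_jn_{j+1}\leq L^{2k_j}\leq\ell_j^{m-2}.$$
For a power $n\leq\bar n_j$ of $L$, let $D_j(n)$ consist of $n$ and the powers of $\ell_j$ smaller than $n$. It has at most $m$ elements, and $D_j(Ln)\subseteq D_j(n)\cup\{Ln\}$ for $n<\bar n_j$.

\textit{The initial state.} Forbid the words $u^J$ with $1\leq|u|\leq N$, and let $Z'\subseteq Z$ be the remaining subshift. These words contribute at most $|\cA|^{N+1}J^{-\alpha}$, which is arbitrarily small for large $J$. In $Z'$, all words of length $NJ$ have least period greater than $N$. By Lemma \ref{marker}, $Z'$ has an $N$-marker $U$. Put $Y_0=(Z')^U$, so that $F(Y_0,Q)$ embeds in $F(Z')$.

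Consider the finitely many elements $\gamma_C$ in the definition of $E_{n_0,D_0(n_0)}$. In $F(Z')$, each of them cyclically permutes three disjoint translates of the clopen set $C$. The corresponding translates of a small clopen neighbourhood of $C$ in $X$ are still disjoint, so $\gamma_C$ is the restriction of an element of $F(X)$. Thus these elements generate an amenable group. A F\o lner set in that group gives a state $\psi_0$ over $Y_0$ whose energy
$$e_0=E_{n_0,D_0(n_0)}(\psi_0)$$
is as small as we wish. None of the constants below depends on $J$ or $\psi_0$.

\textit{The induction.} At stage $j$ we have a subshift $Y_j\subseteq\cA_j^\Z$ and a state $\psi_j$ over it, with energy $e_j=E_{n_j,D_j(n_j)}(\psi_j)$. The letters of $Y_j$ stand for words over $\cA$ of lengths between $NS_j$ and $2^{j+1}NS_j$, and
$$\log|\cA_j|\leq3^{j+1}NS_j\log|\cA|.$$
Replacing letters by these words, we may \textit{expand} words and sequences of $Y_j$ into words and sequences of $Z$. Every sequence of $Z$ either contains the expansion of a word forbidden so far, or is a translate of the expansion of a sequence of $Y_j$. If the subshift becomes empty at any point, we stop.

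Apply Proposition \ref{enlarge}(1) $q_j+1$ times, with $n=n_j,Ln_j,\dots,L^{q_j}n_j$ and $D=D_j(n)$, forbidding the resulting words. We get a subshift $\bar Y_j\subseteq Y_j$ and a state $\bar\psi_j$ over it with
$$E_{\bar n_j,D_j(\bar n_j)}(\bar\psi_j)\leq L^{(2+\eps)(q_j+1)}e_j.$$
If $\diam\bar\psi_j<2L\bar n_j$, forbid also the unavoidable set given by Proposition \ref{enlarge}(2), and stop.

Otherwise we pass to a marker. Put $r=\bar n_j/L$. Every word of length $r$ in $\bar Y_j$ has least period at least $s_j$. For $\theta=0$ this is trivial. For $\theta>0$, a word with a smaller period would expand to a word of $Z$ of length at least $rS_j=L^{k_{j+1}}$ and of period at most
$$2^{j+1}NS_{j+1}\leq2^{j+1}NL^{\theta k_{j+1}}.$$
For large $k_0$, this contradicts $\theta<\theta(Z)$. Lemma \ref{marker} now gives a $\cP_{r+R}$-measurable $s_j$-marker $U_j$, where
$$R=O(s_j^5k_j^4)=O(L^{5\eps k_j}k_j^4).$$
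Since $\bar n_j\geq L^{6\eps k_j}$, we have $r+R\leq\bar n_j/2$ for large $k_0$.

Put $Y_{j+1}=(\bar Y_j)^{U_j}$. Proposition \ref{induce}, with $D'=D_{j+1}(n_{j+1})$, gives a state $\psi_{j+1}$ with
$$e_{j+1}\leq c_2\ell_j^3s_j^{-1}L^{(2+\eps)(q_j+1)}e_j\leq c_2L^7L^{(2-\theta+4\eps)q_j}e_j\leq L^{(2-\theta+5\eps)q_j}e_j,$$
again for large $k_0$. This completes stage $j$, and shows that
\begin{equation}\label{energy}
e_j\leq L^{(2-\theta+5\eps)k_j}e_0.
\end{equation}

\textit{The process stops.} Follow the ratio $\rho$ of the diameter of the current state to the current scale. Proposition \ref{enlarge}(1) changes it to at most $\rho/L+8$, and Proposition \ref{induce} changes it to at most $2L\rho$. Each stage contains at least two enlargements. So the numbers $\rho_j=\diam\bar\psi_j/\bar n_j$ satisfy
$$\rho_{j+1}\leq2\rho_j/L+9.$$
Thus $\rho_j<2L$ for some $j$. The expansions of the finitely many forbidden words then form an unavoidable set for $Z$.

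\textit{The size of the unavoidable set.} By Proposition \ref{enlarge} and \eqref{energy}, the number of words forbidden at stage $j$ is at most
$$c_1N^4\sum_{i=0}^{q_j+1}L^{3i}e_j\leq c_3L^{(2-\theta+8\eps)k_j}e_0,$$
where $c_3$ depends only on $m$ and $L$. Their expansions have length at least $n_jS_j=L^{k_j}$. So all stages together contribute at most $c_3e_0\sum_jL^{-\eps k_j}$ to $\sum|v|^{-\alpha}$. This series converges and $e_0$ is arbitrarily small, so $\delta(Z)\leq\alpha$.
\end{proof}

\begin{cor}\label{threshold}
If $\delta(X)>2$, then $[[X]]$ is not amenable. If $\theta(X)=1$, for example if $X$ contains no $k$-th power $u^k$ for some $k$, then $[[X]]$ is amenable when $\delta(X)<1$ and non-amenable when $\delta(X)>1$.
\end{cor}

\section{Sturmian and Toeplitz families}\label{sec-ex}

\subsection{Sturmian subshifts}
For an irrational $\omega\in(0,1)$, let $X_\omega$ be the orbit closure of the sequence $(\lfloor(i+1)\omega\rfloor-\lfloor i\omega\rfloor)_{i\in\Z}$. We use the following classical facts \cite{MH}, \cite[Chapter 2]{Lothaire}.

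The subshift $X_\omega$ is minimal and has $k+1$ words of length $k$. The numbers of ones in these words take exactly the two values $\lfloor k\omega\rfloor$ and $\lfloor k\omega\rfloor+1$. Conversely, a binary sequence whose subwords satisfy this restriction for all $k$ belongs to $X_\omega$. If the partial quotients of $\omega$ are at most $b$, then every word of $X_\omega$ of length $(b+3)k$ contains all its words of length $k$.

For a compact set $K$ of irrational numbers in $(0,1)$, the description by numbers of ones shows that $X_K=\bigcup_{\omega\in K}X_\omega$ is closed.

\begin{thm}\label{sturm}
Let $K\subseteq(0,1)$ be a nonempty compact set of irrational numbers with partial quotients at most $b$. Then
$$\theta(X_K)=1\qquad\textrm{and}\qquad\delta(X_K)=2\dim_{\mathrm H}K.$$
Hence $[[X_K]]$ is amenable if $\dim_{\mathrm H}K<1/2$, and non-amenable if $\dim_{\mathrm H}K>1/2$.
\end{thm}

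\begin{proof}
Let $v$ be a long word of $X_\omega$, and put $k=\lfloor|v|/(b+3)\rfloor$. Since $v$ has $k+1$ distinct subwords of length $k$, we have $\per(v)>k$. So $\theta(X_K)=1$.

Suppose that $v$ also occurs in $X_{\omega'}$, where $\omega'\in K$. Then the two subshifts have the same words of length $k$, and so $\lfloor j\omega\rfloor=\lfloor j\omega'\rfloor$ for $1\leq j\leq k$. Hence both numbers lie between the last two convergents of $\omega$ with denominators at most $k$. This gives $|\omega-\omega'|\leq(b+1)^3/k^2$. Thus an unavoidable set $W$ yields a cover of $K$ by sets of diameter $O(|v|^{-2})$, $v\in W$. Therefore $\delta(X_K)\geq2\dim_{\mathrm H}K$.

Conversely, $|\omega-a/j|\geq1/((b+2)j^2)$ for $\omega\in K$ and every fraction $a/j$. On a subset of $K$ of diameter less than $1/((b+2)k^2)$, the integers $\lfloor j\omega\rfloor$, $0\leq j\leq k$, are therefore constant. The corresponding subshifts have a common word of length $k$, and by minimality it occurs in all their sequences. Applying this to finite covers of $K$ by small relatively open sets, we get $\delta(X_K)\leq2\dim_{\mathrm H}K$.
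\end{proof}

\begin{example}
Let $K_{1,a}$ be the set of numbers in $(0,1)$ with an infinite continued fraction expansion whose partial quotients belong to $\{1,a\}$. One has
$$\dim_{\mathrm H}K_{1,2}=0.5312\ldots,\qquad\dim_{\mathrm H}K_{1,3}=0.4544\ldots;$$
see \cite{JP} and \cite[Table 1]{CLN}. So the full group of $X_{K_{1,3}}$ is amenable, and that of $X_{K_{1,2}}$ is not. The latter subshift is contained in the subshift of all balanced binary sequences. By Theorem \ref{main}, the full group of the balanced subshift is also non-amenable.
\end{example}

\begin{cor}\label{exponent}
For every $\eps>0$ there is a subshift $X$ without periodic points such that $p_X(n)=O(n^{2+\eps})$ and $[[X]]$ is not amenable. No subshift with $p_X(n)=o(n^2)$ has a non-amenable full group.
\end{cor}

\begin{proof}
The set $K_{1,2}$ is a conformal repeller, so it is Ahlfors regular. An Ahlfors regular compact set contains Ahlfors regular compact subsets of every smaller positive dimension \cite{MS}. Choose such a subset $K$ of dimension $\kappa$, where $1<2\kappa\leq1+\eps$. By Theorem \ref{sturm}, $[[X_K]]$ is not amenable.

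The set $K$ is covered by $O(n^{2\kappa})$ subsets of diameter less than $1/((b+2)(b+3)^2n^2)$, where $b=2$. The Sturmian subshifts belonging to one such subset share a word of length $(b+3)n$. Hence they have the same $n+1$ words of length $n$, and $p_{X_K}(n)=O(n^{1+2\kappa})$. The last statement is contained in Corollary \ref{cor-am}.
\end{proof}

\subsection{Toeplitz subshifts}
By Lemma \ref{cut}, it is cheaper to cut an orbit inside a word with a short period. The next construction uses this to show that the dependence on $\theta$ in Theorem \ref{main} is exact.

\begin{thm}\label{sharp}
For every $\theta\in[0,1]$ there is a subshift $X$ with amenable full group such that $\theta(X)=\theta$ and $\delta(X)=2-\theta$.
\end{thm}

\begin{proof}
Put $n_0=1$, and for $k\geq1$ put
\begin{gather*}
a_k=2^{(k+9)!},\qquad\lambda_k=10\log a_k,\qquad p_k=\max(2\lambda_k,\lceil a_k^\theta\rceil),\qquad j_k=\lceil a_k/p_k\rceil,\\
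n_k=(j_kp_k+2)n_{k-1},\qquad M_k=\lfloor a_k^2/(kp_kn_{k-1}^2)\rfloor,\qquad h_k=(2\lambda_k+4)n_{k-1}.
\end{gather*}
Then $n_{k-1}=a_k^{o(1)}$, $h_{k+1}=a_k^{1+o(1)}$ and $M_k=a_k^{2-\theta-o(1)}$. Also $1\leq M_k\leq(n_k/n_{k-1})^2$, so that $M_1\cdots M_k\leq a_k^2/(kp_k)$.

Choose a set $\mathcal U_k$ of $M_k$ binary words of length $p_k$ whose $M_kp_k$ cyclic subwords of length $\lambda_k$ are all distinct. A random choice works with positive probability. Indeed, since $p_k\geq2\lambda_k$, two given cyclic subwords coincide with probability $2^{-\lambda_k}$, and there are at most $a_k^4<2^{\lambda_k}$ pairs.

For $u\in\mathcal U_k$ and a subshift $Y\subseteq\{0,1,\#\}^\Z$, let $T_uY$ consist of the translates of the sequences
$$\cdots u^{j_k}\#y_{-1}\,u^{j_k}\#y_0\,u^{j_k}\#y_1\cdots,\qquad y\in Y.$$
We call $y$ the derived sequence. For $\mathbf u=(u_k)\in\prod_k\mathcal U_k$, put
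$$X_{\mathbf u}=\bigcap_kT_{u_1}\cdots T_{u_k}\{0,1,\#\}^\Z.$$
By compactness, these sets are nonempty and their union $X$ is a subshift.

The block $u_k^{j_k}$ gives a word of length at least $a_kn_{k-1}$ and period $p_kn_{k-1}$. This word depends only on $u_1,\dots,u_k$ and occurs in every sequence of $X_{\mathbf u}$. For each $k$, these words form an unavoidable set with
$$\sum_v\per(v)/|v|^2\leq M_1\cdots M_k\,p_k/a_k^2\leq1/k.$$
By Theorem \ref{amenable}, $[[X]]$ is amenable.

The symbols $\#$ inserted by $T_u$ are exactly those not preceded by $\#$. By induction, a word $v$ of $X$ of length at least $h_k\geq3n_{k-1}$ determines which of its positions carry the $(k-1)$-st derived sequence. It contains at least $2\lambda_k+4$ consecutive letters of that sequence. Among them there are $\lambda_k+1$ consecutive letters different from $\#$, and the last $\lambda_k$ of these lie inside a block $u_k^{j_k}$. They determine $u_k$ and their own position in the block modulo $p_k$. Consequently $v$ determines $u_k$, and two occurrences of $v$ in one sequence are at distance at least $p_k$.

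If $2h_k\leq|v|<2h_{k+1}$, apply this to the prefix of length $h_k$. It gives $\per(v)\geq\min(|v|/2,p_k)\geq|v|^{\theta-o(1)}$, and so $\theta(X)\geq\theta$. If $h_k\leq|v|<h_{k+1}$, the set of $\mathbf u$ for which $v$ occurs in $X_{\mathbf u}$ has uniform product measure at most $1/M_k\leq|v|^{-(2-\theta)+o(1)}$. For an unavoidable set these measures add up to at least $1$, and so $\delta(X)\geq2-\theta$. By Theorem \ref{main}, both inequalities are equalities.
\end{proof}

\begin{rem}
The criteria in terms of $\delta$ and $\theta$ leave open the range $1\leq\delta(X)\leq2-\theta(X)$, which is a single point when $\theta(X)=1$. We do not know whether amenability always provides unavoidable sets with $\sum\per(v)|v|^{-2-\eps}$ arbitrarily small for each $\eps>0$. This would be a near converse to Theorem \ref{amenable} for all subshifts. The parts of Matte Bon's question concerning free subgroups and the Liouville property are not treated here.
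\end{rem}

\end{document}
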